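# Non-vanishing conductance at disordered quantum Hall transitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two-dimensional lattice Hamiltonians with a magnetic field and an i.i.d. random potential. We prove that between any two Hall plateaux there is an energy at which the longitudinal Landauer conductance of a Corbino sample is bounded below, uniformly in the sample size. The main step is a proof of Thouless's criterion: if the conductance is below a fixed constant with high probability at one large scale, then the energy is localized. We also raise the lower bound on the transport exponent at the transition from 1/4 to the predicted diffusive value 1/2.

## 1. Introduction

### 1.1 The problem and previous results

The longitudinal conductance vanishes on a Hall plateau. At the transition between two plateaux it is predicted to stay of order $e^2/h$ as the sample grows [HHB], and wave packets are predicted to spread diffusively [CD]. Behind the first prediction is the criterion of Thouless [Th, AALR]: a conductance that falls below a fixed constant at one scale flows to zero.

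The best previous rigorous results known to me are these.

* **Without disorder.** Marcelli, Pigozzi and Porta [MPP] computed the critical Kubo conductivity for conical band crossings and found it positive. Fabbri, Marcelli and Giuliani [FMG] computed the full conductivity matrix, and list disorder as an open direction.
* **Delocalization with disorder.** A localization length must diverge between two plateaux [BES, AG]. Germinet, Klein and Schenker [GKS] proved that the $p$-th moment of a wave packet at time $T$ is at least $cT^{p/4-6}$ for random Landau Hamiltonians. Panati, Rojas-Molina and Rossi [PRR] obtained $cT^{p/4-\kappa}$, $\kappa>9$, for lattice Chern insulators. These results do not prevent the conductance from tending to zero.
* **Finite-size criteria.** The criteria of [ASFH, GK] require a Green function at scale $L$ to be smaller than a negative power of $L$. At a transition they therefore give lower bounds that vanish as $L\to\infty$.
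* **Related results.** In one dimension, non-vanishing conductance characterizes absolutely continuous spectrum [BJLP]. The preprint [OA] proves pure point spectrum for the planar Anderson model with uniform disorder and no magnetic field, where there is no Hall transition.

### 1.2 Setting

Let $|x|$ be the maximum norm on $\mathbb Z^2$ and $\Lambda_R=\{|x|\le R\}$. On $\ell^2(\mathbb Z^2)$ let
$$H=H_0+V,\qquad G(z)=(H-z)^{-1}.$$
The operator $H_0$ is bounded and self-adjoint, and $H_0(x,y)=0$ for $|x-y|>r$. It commutes with the magnetic translations by $m\mathbb Z^2$, for some $m\ge1$ and some constant field, possibly zero. We take $r\ge m$. The Hofstadter and Haldane models are of this form.

The $V_x$ are i.i.d. with a bounded density $\rho$ that is continuous almost everywhere. Fix a decomposition into probability densities
$$\rho=(1-q)\rho_1+q\rho_0,\qquad \sqrt{\rho_1}\in H^1(\mathbb R),\qquad 0\le q\le\big(4(2r+1)^2\big)^{-4}.$$
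One exists with $q$ arbitrarily small: approximate $\rho$ from below by squares of smooth bumps with disjoint supports. Correspondingly, mark each site independently with probability $1-q$. Draw $V_x$ from $\rho_1$ at marked sites and from $\rho_0$ elsewhere. Let $\Omega$ be the set of marked sites, and let $\chi_S$ be the indicator of $S\cap\Omega$.

If $\sqrt\rho\in H^1$ we take $q=0$, so that $\chi_S=1_S$. This covers Gaussian, Cauchy and compactly supported $C^2$ densities. The marks are needed only for rougher laws, such as the uniform one.

**Conductance.** The sample is the annulus $\Lambda_{2L}\setminus\Lambda_L$. Its contacts are $A_L=\Lambda_L$ and $B_L=\Lambda_{3L}\setminus\Lambda_{2L}$. Put
$$K_L(z)=H|_{\Lambda_{3L}}-z-\frac iL\chi_{A_L\cup B_L},\qquad g_L(z)=\frac4{L^2}\big\|\chi_{B_L}K_L(z)^{-1}\chi_{A_L}\big\|_2^2,$$
where $\|\cdot\|_2$ is the Hilbert–Schmidt norm. For real $E$, a null vector of $K_L(E)$ is an eigenvector of $H|_{\Lambda_{3L}}$ with eigenvalue $E$. Hence $K_L(E)$ is almost surely invertible.

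The number $g_L(E)$ is the Landauer conductance, in units of $e^2/h$, when a wide-band lead of strength $1/L$ is attached to each marked contact site. This strength absorbs an incoming wave over a distance comparable to the width of the contact. Rescaling $H$ allows any fixed multiple of it. No edge joins the two contacts, so $g_L$ measures bulk longitudinal transport.

**Localization.** We write $E\in\Sigma_{\rm loc}$ if there are $C,c,\zeta>0$ such that
$$\mathbb E|G(x,y;E'+i\eta)|^{1/4}\le Ce^{-c|x-y|^\zeta}\tag{1}$$
for all $x,y$, all $\eta\ne0$ and all $E'$ near $E$. This implies spectral and dynamical localization near $E$ [AW, Ch. 7]. Spectral gaps belong to $\Sigma_{\rm loc}$.

On $\Sigma_{\rm loc}$ the Hall conductance is $\sigma_H(E)=2\pi i\,\mathcal T(P_E[[X_1,P_E],[X_2,P_E]])$. Here $P_E$ is the Fermi projection and $\mathcal T$ is the trace per unit area.

### 1.3 New results

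**Theorem 1 (Thouless's criterion).** There are $g_*\in(0,1)$ and $L_*<\infty$, depending only on $r$, $\|H_0\|$ and $\rho_1$, such that for every $E\in\mathbb R$ the following are equivalent.

* (a) $\mathbb P(g_L(E)\ge g_*)<g_*$ for some $L\ge L_*$.
* (b) $E\in\Sigma_{\rm loc}$.
* (c) There are $C,c,\zeta>0$ with $\mathbb E\,g_L(E)\le Ce^{-cL^\zeta}$ for all $L$.

**Theorem 2 (the transition conducts).** Let $E_-<E_+$ belong to $\Sigma_{\rm loc}$, with $\sigma_H(E_-)\ne\sigma_H(E_+)$. Then there is $E_c\in(E_-,E_+)\setminus\Sigma_{\rm loc}$, and
$$\mathbb P\big(g_L(E_c)\ge g_*\big)\ge g_*\qquad\text{for every }L\ge L_*.$$
In particular, $\liminf_{L\to\infty}\mathbb E\,g_L(E_c)\ge g_*^2>0$.

The hypothesis holds, for example, if $H_0$ has a gap with non-zero Chern number and $\|V\|_\infty$ is less than half its width. Take $E_+$ at the middle of the gap and $E_-$ below the spectrum.

For the dynamics, let $\mathcal C=\{0,\dots,m-1\}^2$ and, following [GKS], set
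$$\mathcal M(p,\varphi,T)=\frac1T\int_0^\infty e^{-t/T}\,\mathbb E\big\|\langle x\rangle^{p/2}e^{-itH}\varphi(H)1_{\mathcal C}\big\|_2^2\,dt .$$

**Theorem 3 (diffusive exponent).** Let $E\notin\Sigma_{\rm loc}$, for instance $E=E_c$. Let $\varphi\in C_c^\infty(\mathbb R)$ equal $1$ near $E$, and let $p>0$. Then, for some $c>0$ and all large $T$,
$$\mathcal M(p,\varphi,T)\ge c\,T^{p/2-2}.$$
If $q=0$, the exponent improves to $p/2-3/2$. In either case the local transport exponent of [GKS] satisfies $\beta(E)\ge1/2$.

Section 7 proves the criterion for Cauchy disorder in every dimension, with contacts whose strength does not depend on $L$.

The conductance bounds concern finite samples. I do not prove that $g_L(E_c)$ has a limit, or that the infinite-volume Kubo conductivity is positive.

### 1.4 Method

The method resembles that of [MPP], which builds on [GLMP]. A real integration is deformed into the complex plane, so that the propagators acquire an imaginary frequency. That frequency replaces the missing spectral gap for all perturbations whose spatial gradient is no larger than it.

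Here we deform an integral over a real *shift of the potential* in a region, instead of an integral over time. The imaginary shift $-i\gamma$ turns the region into a contact. A cutoff with gradient $1/L$ inside a contact costs a factor $1/(\gamma L)$. On the other hand, a shift of size $\gamma$ on $L^2$ sites changes probabilities little when $\gamma L$ is small. This is the Harris-type estimate of [CCFS]. With $\gamma=a/L$, both costs are independent of $L$. We obtain approximate circuit laws for quantum conductances with scale-independent constants, and these close a multiscale induction of the type in [Sp].

The replacement of a Cauchy average by an imaginary potential is due to Lloyd [Ll]. The dimension-free weak-$L^1$ bound is from [AENSS]. Absorbing ports, Cauchy closing of ports, potential shifts and this weak bound also appear in [OA]. There a bootstrap derives a fixed-energy fractional-moment estimate from the vanishing of an infinite-volume scattering energy. No result of [OA] is used here.

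## 2. Preliminaries

We use three standard facts.

* **(F1)** $\mathbb E|G(x,y;z)|^{1/2}\le C$, uniformly in $x,y$ and non-real $z$ [ASFH, Lemma 2.1].
* **(F2)** If $\operatorname{dist}(z,\operatorname{spec}H)\ge s>0$, then $|G(x,y;z)|\le C_se^{-c_s|x-y|}$ for every $V$ (Combes–Thomas, see [AW, Ch. 10]).
* **(F3)** If $\Gamma$ is a matrix with $\operatorname{Im}\Gamma<0$ and $X,Y$ are Hilbert–Schmidt, then
$$\operatorname{Leb}\{t\in\mathbb R:\|X(\Gamma+t)^{-1}Y\|_2>s\}\le C\|X\|_2\|Y\|_2/s,$$
with an absolute constant $C$ [AENSS, Lemma 3.1].

In Sections 2–4 we fix $z$ with $\eta=\operatorname{Im}z>0$, an integer $L\ge6r$, and $a\in(0,1]$. We put
$$\gamma=\frac aL,\qquad \nu(dt)=\frac{\gamma\,dt}{\pi(t^2+\gamma^2)}.$$
In these sections the constants $C,c>0$ depend only on $r$, $\|H_0\|$ and $\rho_1$.

Let $\tilde H$ be self-adjoint, let $W\ge0$ be bounded, and put $\tilde G=(\tilde H-z-iW)^{-1}$. The resolvent identity gives
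$$\operatorname{Im}\tilde G=\tilde G^*(\eta+W)\tilde G=\tilde G(\eta+W)\tilde G^*,\qquad\|W^{1/2}\tilde GW^{1/2}\|\le1.\tag{2}$$
The norm bound holds because $Z=W^{1/2}\tilde GW^{1/2}$ satisfies $Z^*Z\le\operatorname{Im}Z$.

**Lemma 1 (shifts).** Let $D\subset\Lambda_{20L}$ be deterministic. For fixed $t\in\mathbb R$, the laws of $(V,\Omega)$ and $(V+t\chi_D,\Omega)$ differ by at most $CL|t|$ in total variation. If $t$ is independent of $(V,\Omega)$ and has law $\nu$, they differ by at most $C\sqrt a$.

*Proof.* Let $J=\|(\sqrt{\rho_1})'\|_{L^2}$. The Hellinger affinity $\alpha=\int\sqrt{\rho_1(v)\rho_1(v-t)}\,dv$ is at least $1-J^2t^2/2$. Condition on $\Omega$ and let $n=|D\cap\Omega|\le CL^2$. The total variation distance is at most $\sqrt{1-\alpha^{2n}}\le\sqrt n\,J|t|$. For the second claim, use $\nu(|t|>\sqrt a/L)\le\sqrt a$. ∎

Call $\Omega$ *regular* (at scale $L$) if every ring $D=\Lambda_{R+L}\setminus\Lambda_R$, with integer $0\le R\le20L$, has a *cutoff* $f:\mathbb Z^2\to[0,1]$ satisfying
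$$f=1\text{ on }\Lambda_{R+r},\quad f=0\text{ off }\Lambda_{R+L-r},\quad[H_0,f]=\chi_D[H_0,f]\chi_D,\quad\|[H_0,f]\|\le C/L.\tag{3}$$

**Lemma 2.** $\Omega$ is regular with probability at least $1-Ce^{-cL}$.

*Proof.* Consider paths with steps of length at most $r$. A step costs $1$ if both its endpoints are marked, and $0$ otherwise. Let $d(x)$ be the least cost of a path from $\Lambda_{R+r}$ to $x$. Put $n=\lfloor L/r\rfloor-2$ and $f=(1-2d/n)_+$.

If $|x-y|\le r$, then $|f(x)-f(y)|\le2/n$, and $f(x)=f(y)$ unless both sites are marked. So (3) holds provided $d\ge n/2$ outside $\Lambda_{R+L-r}$.

If this fails, some self-avoiding path of $n$ steps starting in $\Lambda_{R+r}$ costs less than $n/2$. It then contains more than $n/4$ unmarked sites. The probability of this is at most
$$|\Lambda_{R+r}|\,(2r+1)^{2n}\,2^{n+1}q^{n/4}\le CL^22^{-n}.$$
Sum over $R$. ∎

Put $\Delta=\sqrt a+e^{-cL}$. For non-negative functions $\xi,\xi'$ of $(V,\Omega)$, write
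$$\xi\prec\xi'\quad\text{if}\quad\mathbb P\big(\xi>Ca^{-C}\xi'\big)\le C\Delta .$$
This relation can be chained a bounded number of times. Lemmas 1 and 2 give the following.

**Shift principle.** Fix $D\subset\Lambda_{20L}$. Suppose that for every $V$ and every regular $\Omega$,
$$\xi(V+t\chi_D)\le Ca^{-C}\xi'(V+t\chi_D)$$
for all $t$ outside a set of $\nu$-measure at most $Ca$. Then $\xi\prec\xi'$.

## 3. Four circuit laws

For disjoint $A,B\subset\mathbb Z^2$ with $A$ finite, define
$$G_{A\cup B}=(H-z-i\gamma\chi_{A\cup B})^{-1},\qquad\tau(A,B)=\gamma\|\chi_BG_{A\cup B}\chi_A\|_2 .$$
A real shift inside a contact has a controlled effect. If $D\subset A$ or $D\subset B$, then
$$\tau(A,B;V)\le(1+|t|/\gamma)\,\tau(A,B;V+t\chi_D).\tag{4}$$
Indeed, let $G'$ be the resolvent with the shifted potential. For $D\subset A$,
$$\chi_BG_{A\cup B}\chi_A=\chi_BG'\chi_A\,(1+t\chi_DG_{A\cup B}\chi_A),$$
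and (2) bounds the last factor. The case $D\subset B$ is symmetric.

The first law is the complex deformation.

**Lemma 3 (monotonicity).** Let $A'\subset A$ and $D=A\setminus A'$. Put
$$G(t)=(H+t\chi_D-z-i\gamma\chi_{A'\cup B})^{-1},\qquad F(t)=\gamma\chi_BG(t)\chi_{A'},$$
so that $\|F(t)\|_2=\tau(A',B;V+t\chi_D)$ for real $t$. Then
$$\int F\,d\nu=\gamma\chi_BG_{A\cup B}\chi_{A'},\qquad\int\|F\|_2^2\,d\nu\le\tau(A,B)^2.\tag{5}$$
Moreover, if $A'\subset A$ and $B'\subset B$, and both differences lie in $\Lambda_{20L}$, then $\tau(A',B')\prec\tau(A,B)$.

*Proof.* The function $G(t)$ is analytic and bounded by $1/\eta$ for $\operatorname{Im}t\le0$. Poisson's formula gives
$$\int G(t)\,d\nu=G(-i\gamma)=G_{A\cup B}=:\hat G.$$
This proves the identity in (5).

Let $Y=(\eta+\gamma\chi_{A'\cup B})^{1/2}$. For a vector $\phi$, two applications of (2) give
$$\int\|YG(t)^*\phi\|^2d\nu=\langle\phi,\operatorname{Im}\hat G\,\phi\rangle=\|Y\hat G^*\phi\|^2+\gamma\|\chi_D\hat G^*\phi\|^2 .$$
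Thus the variance of $YG(t)^*\phi$ under $\nu$ equals $\gamma\|\chi_D\hat G^*\phi\|^2$. Since $Y^2\ge\gamma\chi_{A'}$, the variance of $\chi_{A'}G(t)^*\phi$ is at most $\|\chi_D\hat G^*\phi\|^2$. Adding the squared norm of its mean,
$$\int\|\chi_{A'}G(t)^*\phi\|^2d\nu\le\|\chi_A\hat G^*\phi\|^2 .$$
Summing over the basis vectors $\phi$ at the sites of $B\cap\Omega$ proves the inequality in (5).

Outside a set of $\nu$-measure $2a$, we have $|t|\le\gamma/a$ and $\|F(t)\|_2\le a^{-1/2}\tau(A,B;V)$. By (4) and the shift principle, $\tau(A',B)\prec\tau(A,B)$. To shrink $B$, repeat the argument with $G(t)\phi$ in place of $G(t)^*\phi$ and $\phi$ in the inner contact. ∎

**Lemma 4 (parallel law).** Let $A\subset\Lambda_{20L}$ be the disjoint union of deterministic sets $A_1,\dots,A_n$. For every $s>0$,
$$\mathbb P\big(\tau(A,B)>2\sqrt n\,s\big)\le4n\sum_{k=1}^n\Big[\mathbb P\big(\tau(A_k,B)>s\big)+C\sqrt a\Big].$$

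*Proof.* Write $\tau=\tau(A,B)$, and let $F_k$ be the function of Lemma 3 for $A'=A_k$. Suppose that $\nu(\|F_k\|_2>s)\le1/(4n)$ for every $k$. By (5) and Cauchy–Schwarz,
$$\gamma\|\chi_BG_{A\cup B}\chi_{A_k}\|_2\le\int\|F_k\|_2\,d\nu\le s+\frac\tau{2\sqrt n}.$$
The squares of the left sides add up to $\tau^2$. Hence $\tau\le\sqrt n\,s+\tau/2$, that is, $\tau\le2\sqrt n\,s$.

By Markov's inequality and Lemma 1, the supposition fails for a given $k$ with probability at most $4n[\mathbb P(\tau(A_k,B)>s)+C\sqrt a]$. ∎

For concentric contacts write $\tau[R,R']=\tau(\Lambda_R,\Lambda_{R'}^c)$. The next law says that a contact of thickness $L$ hides what lies behind it.

Let $L\le R$ and $R+L\le R'\le20L$. Put $A=\Lambda_R$, $B=\Lambda_{R'}^c$ and $N=\Lambda_{R'+L}\setminus\Lambda_{R-L}$. Call $K=\tilde H-z-iW$ *admissible for $(R,R')$* if:

* $\tilde H$ is self-adjoint, has range $r$ and bounded off-diagonal part, and $\tilde H(x,y)=H(x,y)$ for $x,y\in N$;
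* $W\ge0$ is a bounded function, and $\frac aL\chi_{A\cup B}\le W\le\frac1L\chi_{A\cup B}$ on $N$.

Set $\tau(K)=\|W^{1/2}1_BK^{-1}1_AW^{1/2}\|_2$. Finite-volume Hamiltonians are extended by zero.

**Lemma 5 (screening).** If $\Omega$ is regular and $K_1,K_2$ are admissible, then $\tau(K_1)\le Ca^{-2}\tau(K_2)$.

*Proof.* Suppose first that $K_1$ and $K_2$ have the same matrix elements within $\Lambda_{R'}$. Let $f$ be the cutoff of $D=\Lambda_{R'+L}\setminus\Lambda_{R'}$. By (3),
$$Q:=K_1f-fK_2=[H_0,f]-i(W_1-W_2)f$$
satisfies $Q=\chi_DQ\chi_D$ and $\|Q\|\le C/L$. Since $f=1$ on $A$, we have $K_1^{-1}1_A=(f-K_1^{-1}Q)K_2^{-1}1_A$. Therefore
$$W_1^{1/2}1_BK_1^{-1}1_A=W_1^{1/2}1_B\,(f-K_1^{-1}Q)\,\chi_DK_2^{-1}1_A .$$
Now $W_1=W_2$ on $A$, and $\chi_D\le(L/a)W_j$ for $j=1,2$. With (2) this gives
$$\tau(K_1)\le\Big(L^{-1/2}+(L/a)^{1/2}\,\frac CL\Big)(L/a)^{1/2}\,\tau(K_2)\le\frac Ca\,\tau(K_2).$$

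Suppose next that $K_1$ and $K_2$ agree outside $\Lambda_R$. Let $1-h$ be the cutoff of $\Lambda_R\setminus\Lambda_{R-L}$, and put $Q'=hK_1-K_2h$. Then $1_BK_1^{-1}=1_BK_2^{-1}(h-Q'K_1^{-1})$, and the same estimate follows.

In general, define $K_3(x,y)=K_1(x,y)$ for $x,y\in\Lambda_{R'}$, and $K_3(x,y)=K_2(x,y)$ otherwise. This operator is admissible. It agrees with $K_1$ within $\Lambda_{R'}$ and with $K_2$ outside $\Lambda_R$. Apply the two cases in turn. ∎

**Lemma 6 (series law).** Suppose $R_1\ge L$, $R_{j+1}\ge R_j+L$ for $j=1,2,3$, and $R_4\le20L$. Then
$$\tau[R_1,R_4]\prec\tau[R_1,R_2]\,\tau[R_3,R_4].$$

*Proof.* Let $\Omega$ be regular. Put $A=\Lambda_{R_1}$, $M=\Lambda_{R_3}\setminus\Lambda_{R_2}$ and $B=\Lambda_{R_4}^c$. Define
$$\hat G=G_{A\cup M\cup B},\qquad X=\chi_B\hat G\chi_M,\qquad Y=\chi_M\hat G\chi_A .$$
Then
$$\gamma^2\|X\|_2\|Y\|_2\le\Pi:=\tau(A\cup M,B)\,\tau(A,M\cup B).$$

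Let $f$ be the cutoff of $\Lambda_{R_2+L}\setminus\Lambda_{R_2}\subset M$. Since $f=1$ on $A$ and $f=0$ on $B$,
$$\chi_B\hat G\chi_A=\chi_B[\hat G,f]\chi_A=-X[H_0,f]Y .$$

Let $G(t)=(H+t\chi_M-z-i\gamma\chi_{A\cup B})^{-1}$ and $w=t+i\gamma$. On the range of $\chi_M$ we have $\chi_MG(t)\chi_M=(\Gamma+t)^{-1}$, where $\Gamma=(\chi_MG(0)\chi_M)^{-1}$ has negative imaginary part. The resolvent identity, applied twice, yields
$$\chi_BG(t)\chi_A=-X[H_0,f]Y-w\,XY+w^2X(\Gamma+t)^{-1}Y.\tag{6}$$

The density of $\nu$ is at most $1/(\pi\gamma)$. So by (F3), outside a set of $\nu$-measure $Ca$,
$$|t|\le\gamma/a\qquad\text{and}\qquad\|X(\Gamma+t)^{-1}Y\|_2\le\frac{\|X\|_2\|Y\|_2}{a\gamma}.$$
For these $t$, (6) and then (4) give
$$\tau(A,B;V+t\chi_M)\le Ca^{-3}\,\Pi(V)\le Ca^{-5}\,\Pi(V+t\chi_M).$$
The shift principle gives $\tau(A,B)\prec\Pi$.

Finally, $\hat G^{-1}$ is admissible both for $(R_1,R_2)$ and for $(R_3,R_4)$. Lemma 5 therefore gives $\Pi\le Ca^{-4}\tau[R_1,R_2]\,\tau[R_3,R_4]$. ∎

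## 4. The renormalization inequality

**Proposition 7.** There are $C_1\ge10$ and $c_1>0$ such that, for all $L\ge6r$, $\operatorname{Im}z>0$, $0<a\le1/10$ and $\varepsilon>0$,
$$\mathbb P\big(g_{10L}(z)>C_1a^{-C_1}\varepsilon^2\big)\le C_1\Big[\mathbb P\big(g_L(z)>\varepsilon\big)^2+\sqrt a+e^{-c_1L}\Big].$$

*Proof.* Let $b=\mathbb P(g_L(z)>\varepsilon)$ and $(R_1,R_2,R_3)=(10L,14L,18L)$.

*Step 1: each of three barriers is likely to insulate.* The operator $K_L(z)$ is admissible for $(L,2L)$, and $\tau(K_L)=\frac12\sqrt{g_L}$. Hence $\tau[L,2L]\prec\sqrt{g_L}$ by Lemma 5. Translating both contacts by a vector in $m\mathbb Z^2$ does not change the law of $\tau[L,2L]$.

Partition $\Lambda_{R_i}$ into $n\le C$ sets $A_k\subset x_k+\Lambda_L$, with $x_k\in\Lambda_{R_i}\cap m\mathbb Z^2$. The set $B=\Lambda_{R_i+2L}^c$ is contained in $x_k+\Lambda_{2L}^c$. Lemma 3 gives
$$\tau(A_k,B)\prec\tau(x_k+\Lambda_L,\;x_k+\Lambda_{2L}^c).$$
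Lemma 4 now gives
$$\mathbb P\big(\tau[R_i,R_i+2L]>Ca^{-C}\sqrt\varepsilon\big)\le C(b+\Delta).$$

*Step 2: independence.* Let $N_i=\Lambda_{R_i+3L}\setminus\Lambda_{R_i-L}$. Define $\tau_i$ like $\tau[R_i,R_i+2L]$, but with the Hamiltonian and both contacts restricted to $N_i$. The $N_i$ are disjoint, so $\tau_1,\tau_2,\tau_3$ are independent.

By Lemma 5, $\tau_i\prec\tau[R_i,R_i+2L]\prec\tau_i$. Thus $\mathbb P(\tau_i>s)\le C(b+\Delta)$ for a suitable $s=Ca^{-C}\sqrt\varepsilon$. By independence, at least two of the $\tau_i$ are at most $s$, except with probability $C(b+\Delta)^2\le C'(b^2+\Delta)$.

*Step 3: two barriers in series.* Since $a\le1/10$, the operator $K_{10L}(z)$ is admissible for $(10L,20L)$. For each of the three pairs $i<j$, apply Lemmas 5, 3, 6 and 5, in this order:
$$\sqrt{g_{10L}}\prec\tau[10L,20L]\prec\tau[R_i,R_j+2L]\prec\tau[R_i,R_i+2L]\,\tau[R_j,R_j+2L]\prec\tau_i\tau_j .$$
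Together with Step 2, this gives $\sqrt{g_{10L}}\le Ca^{-C}\varepsilon$, except with probability $C(b^2+\Delta)$. ∎

## 5. Proof of Theorem 1

Set
$$\kappa=8C_1+2,\qquad\delta_0=(3C_1)^{-2},\qquad\delta_{k+1}=\delta_k^{3/2},\qquad g_*=\delta_0^\kappa .$$
Choose $L_*\ge6r$ with $e^{-c_1L_*}\le\delta_0^2$. We may assume that $c_1$ is no larger than the constant $c$ of Lemma 2.

### (a) implies (b)

*Decay of the conductance.* Let (a) hold at the scale $L_0$, and put $L_k=10^kL_0$. Almost surely, $g_{L_0}(z)$ is continuous at $z=E$. The inequality in (a) is strict and $g_*\le\delta_0$. So by Fatou's lemma there is $\eta_0>0$ such that
$$\mathbb P\big(g_{L_k}(z)>\delta_k^\kappa\big)\le\delta_k\qquad\text{for }|\operatorname{Re}z-E|<\eta_0,\quad0<\operatorname{Im}z<\eta_0\tag{7}$$
holds with $k=0$.

Suppose (7) holds for $k$. Apply Proposition 7 with $a=\delta_k^4$ and $\varepsilon=\delta_k^\kappa$. We have $e^{-c_1L_k}\le\delta_k^2$, and
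$$C_1a^{-C_1}\varepsilon^2=C_1\delta_k\,\delta_{k+1}^\kappa\le\delta_{k+1}^\kappa,\qquad3C_1\delta_k^2\le\delta_{k+1}.$$
Hence (7) holds for all $k$.

*From the conductance to the Green function.* Fix $z$ as in (7). Write $L=L_k$, $\delta=\delta_k$, $A=A_L$, $B=B_L$, $G=G(z)$ and
$$K_A=H-z-\tfrac iL\chi_A .$$
Let $x\in\Lambda_r$ and $y\notin\Lambda_{3L}$. Suppose that $\Omega$ is regular. Let $1-h$ be the cutoff of $\Lambda_L\setminus\Lambda_0$, and let $f$ be the cutoff of $B$. The operators
$$Q_1=K_Ah-h(H-z),\qquad Q_2=K_Af-fK_L$$
have norm at most $C/L$. They satisfy $Q_1=\chi_AQ_1\chi_A$ and $Q_2=\chi_BQ_2\chi_B$, as well as
$$K_A^{-1}Q_1G=hG-K_A^{-1}h,\qquad K_A^{-1}Q_2K_L^{-1}=fK_L^{-1}-K_A^{-1}f .$$
Since $h(x)=f(y)=0$, $h(y)=1$ and $f=1$ on $A$, it follows that
$$G(y,x)=-\big(K_A^{-1}Q_2\,\chi_BK_L^{-1}\chi_A\,Q_1G\big)(y,x).\tag{8}$$
The resolvent identity and (2) also give $K_A^{-1}=G+G\chi_AZ\chi_AG$ with $\|Z\|\le2/L$.

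Consider the event that $\Omega$ is regular, $g_L(z)\le\delta^\kappa$, and $|G(u,v)|\le1/\delta$ for all $u,v\in\Lambda_{3L}\cup\{y\}$. By Lemma 2, (7) and (F1), its complement has probability at most $CL^4\delta^{1/2}$. On this event, (8) gives
$$|G(y,x)|\le CL^2\delta^{-3}\sqrt{g_L(z)}\le CL^2\delta .$$
On the complement we use Cauchy–Schwarz and (F1). Altogether,
$$\mathbb E|G(y,x)|^{1/4}\le CL_k^2\,\delta_k^{1/4}.$$

For distant $y$, choose $k$ with $3L_k<|y|\le3L_{k+1}$. We have $\delta_k=\exp(-c'L_k^\zeta)$, with $\zeta=\log_{10}(3/2)$ and $c'>0$ depending on $L_0$. This gives (1) for these $x,y,z$.

Covariance under $m\mathbb Z^2$ removes the restriction on $x$. Fact (F1) covers bounded distances, and (F2) covers $\operatorname{Im}z\ge\eta_0$. Taking adjoints covers $\operatorname{Im}z<0$.

### (b) implies (c), and (c) implies (a)

Let $L\ge6r$ and $\operatorname{Im}z>0$. Keep the notation above, and put $K=K_A-\frac iL\chi_B$. Two resolvent identities give
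$$\chi_BK^{-1}\chi_A=\big(1+\tfrac iL\chi_BK^{-1}\chi_B\big)\,\chi_BG\chi_A\,\big(1+\tfrac iL\chi_AK_A^{-1}\chi_A\big).$$
By (2), both outer factors have norm at most $2$. Lemma 5 with $a=1$ compares $K_L$ with $K$. Thus, for regular $\Omega$,
$$g_L(z)\le CL^{-2}\sum_{x\in A_L,\;y\in B_L}|G(y,x;z)|^2.\tag{9}$$
For every $\Omega$, (2) gives $g_L(z)\le CL^2$.

Under (b), raise (9) to the power $1/8$, take expectations, and use $g_L\le CL^2g_L^{1/8}$. With Lemma 2 this yields
$$\mathbb E\,g_L(E+i\eta)\le CL^6e^{-cL^\zeta}+CL^2e^{-cL}.$$
Letting $\eta\downarrow0$ proves (c). Finally, (c) implies (a) by Markov's inequality. ∎

## 6. Proofs of Theorems 2 and 3

### Proof of Theorem 2

We recall the standard reason why $\sigma_H$ is locally constant on $\Sigma_{\rm loc}$. Use the contour representation of $P_E$ from [AG, proof of Theorem 2]. On its vertical segment, $|G|\le|\eta|^{-3/4}|G|^{1/4}$. The other segments give an exponentially decaying kernel. Hence (1) implies
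$$\mathbb E|P_E(x,y)|\le Ce^{-c|x-y|^{\zeta}}$$
for some $\zeta>0$, locally uniformly in $E\in\Sigma_{\rm loc}$. Under this decay, $\sigma_H(E)$ is an integer [BES, AG]. See also [PRR] for several sites per cell.

Up to a constant factor, $\sigma_H(E)$ equals
$$\sum_{x\in\mathcal C}\sum_{u,v}\,(u-x)\wedge(v-x)\;\mathbb E\big[P_E(x,u)P_E(u,v)P_E(v,x)\big].$$
This sum converges locally uniformly on $\Sigma_{\rm loc}$. Each term is continuous in $E$, because a fixed energy is almost surely not an eigenvalue. So $\sigma_H$ is continuous and integer-valued on $\Sigma_{\rm loc}$.

Since $\sigma_H(E_-)\ne\sigma_H(E_+)$, some $E_c\in(E_-,E_+)$ lies outside $\Sigma_{\rm loc}$. By Theorem 1, condition (a) fails at $E_c$. This is the claim. ∎

### Proof of Theorem 3

Theorem 1 gives $\mathbb E\sqrt{g_L(E)}\ge g_*^{3/2}$ for $L\ge L_*$. We first extend this bound to nearby complex energies. By the resolvent identity and (2),
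$$\big|\sqrt{g_L(z)}-\sqrt{g_L(E)}\big|\le2|z-E|\,\big(\operatorname{tr}\operatorname{Im}K_L(z)^{-1}\big)^{1/2}\big(\operatorname{tr}\operatorname{Im}K_L(E)^{-1}\big)^{1/2}.$$

For $\operatorname{Im}z>0$ we have $K_L(z)^{-1}(x,x)=(V_x-w)^{-1}$, where $\operatorname{Im}w>0$ and $w$ depends only on the marks and on the other potentials. For either mark at $x$, the corresponding part of the density of $V_x$ is at most $\rho$. Hence $\mathbb E\operatorname{Im}K_L(z)^{-1}(x,x)\le2\pi\|\rho\|_\infty$. Fatou's lemma gives the same bound at $z=E$. Consequently
$$\mathbb E\big|\sqrt{g_L(z)}-\sqrt{g_L(E)}\big|\le CL^2|z-E| .$$

So there are $c_0,c>0$ such that $\mathbb E\,g_L(z)\ge c$ whenever $|z-E|\le c_0L^{-2}$ and $\operatorname{Im}z>0$. Irregular $\Omega$ contribute at most $CL^2e^{-cL}$ to this expectation. By (9) and covariance, for such $z$ and large $L$,
$$\sum_{x\in\mathcal C}\ \sum_{|y-x|>L}\mathbb E|G(y,x;z)|^2\ge c.\tag{10}$$

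Next we insert the energy filter. The functions $F_z(u)=(1-\varphi(u))/(u-z)$ are bounded in every Sobolev space $H^n(\mathbb R)$, uniformly for $z$ near $E$. Also, $|e^{itH}(y,x)|\le e^{C|t|-|x-y|}$, by the Dyson series in $H_0$. Fourier inversion then gives $|F_z(H)(y,x)|\le C_n|x-y|^{-n}$ for every $n$. Hence, for large $L$, (10) also holds with $G(z)\varphi(H)$ in place of $G(z)$ and a smaller $c$.

By Plancherel's theorem,
$$\mathcal M(p,\varphi,T)=\frac1{2\pi T}\int_{\mathbb R}\mathbb E\Big\|\langle x\rangle^{p/2}G\big(E'+\tfrac i{2T}\big)\varphi(H)1_{\mathcal C}\Big\|_2^2\,dE' .$$
Take $L=\lfloor\sqrt{c_0T}\rfloor$ and keep only $|E'-E|\le1/(2T)$. This gives $\mathcal M\ge cT^{-2}L^p\ge c'T^{p/2-2}$.

If $q=0$, then $g_L(E+t;V)=g_L(E;V-t)$. Lemma 1 gives $\mathbb P(g_L(E')\ge g_*)\ge g_*/2$ for all $|E'-E|\le c/L$. The argument above applies around each such $E'$, with uniform constants. We may therefore integrate over an interval of length $c/L$, which gives $\mathcal M\ge cT^{-1}L^{p-1}\ge c'T^{p/2-3/2}$. ∎

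## 7. Cauchy disorder in every dimension

The dimension and the weak contacts were needed because of Lemma 1. For Cauchy disorder that lemma is unnecessary.

**Theorem 4.** Let $d\ge1$, let $H_0$ be as in Section 1.2 but on $\mathbb Z^d$, and let $\rho(v)=\lambda/(\pi(v^2+\lambda^2))$. Define $K_L(z)$ from $H|_{\Lambda_{3L}}-z$ by replacing $V_x$ with $-i\lambda$ on $A_L\cup B_L$. Put $g_L=4\lambda^2\|1_{B_L}K_L^{-1}1_{A_L}\|_2^2$. Then there are $g_*>0$ and $L_*$ such that
$$\mathbb P\big(g_L(E)\ge g_*\big)\ge g_*\qquad\text{for all }E\notin\Sigma_{\rm loc}\text{ and }L\ge L_*.$$
In particular, for $d=2$, Theorem 2 holds with these contacts.

*Proof.* We prove that (a) implies (b), listing the changes to the argument above. Take $\Omega=\mathbb Z^d$. Let $G_S$ be the resolvent with $V_x$ replaced by $-i\lambda$ on $S$, and put $\tau(A,B)=\lambda\|1_BG_{A\cup B}1_A\|_2$. The number $a$ now serves only as the parameter in $\prec$. Constants may depend on $d$ and $\lambda$.

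*Lemmas 3 and 4.* Let $\mathbb E_D$ denote the average over the potentials in a finite set $D\subset S$. Poisson's formula in each variable gives $\mathbb E_DG_{S\setminus D}=G_S$. The proofs therefore apply with $\mathbb E_D$ in place of $\int d\nu$. Neither Lemma 1 nor (4) is needed, since $\tau(A,B)$ does not depend on the potentials being averaged.

*Lemma 5.* Now require admissible operators to agree with $G_{A\cup B}^{-1}$ on $N$. Then $Q=[H_0,f]$, and the same proof gives $\tau(K_1)\le C\tau(K_2)$.

*Lemma 6.* Keep $\hat G,X,Y,f,\Pi$ as in its proof. On $\ell^2(M)$ put
$$U=\operatorname{diag}\frac{V_x-i\lambda}{V_x+i\lambda},\qquad S=1+2i\lambda\,1_M\hat G1_M .$$
By (2), $S$ is a strict contraction. The resolvent identity gives
$$1_BG_{A\cup B}1_A=-X[H_0,f]Y-2i\lambda\,X(S-U)^{-1}Y .$$
The entries of $U$ are independent uniform phases, independent of $X,Y,S$. We may thus replace $U$ by $uU$, where $u=(t-i)/(t+i)$ and $t$ is an independent standard Cauchy variable. The matrix $\Gamma=i(U^*S+1)(U^*S-1)^{-1}$ has negative imaginary part, and
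$$2i(S-uU)^{-1}=\big[(t+i)-(t+i)^2(\Gamma+t)^{-1}\big]U^* .$$
This has the form (6), with $U^*Y$ in place of $Y$ in the last two terms. So (F3) gives $\tau(A,B)\prec\Pi$, and screening finishes the proof of the series law.

Proposition 7 and (7) now follow as before. In (8), the operators $Q_1,Q_2,Z$ contain potentials. Add the condition $|V_v|\le1/\delta$ for all $v\in\Lambda_{3L}$, which fails with probability at most $CL^d\delta$. The estimate becomes $|G(y,x)|\le CL^C\delta^{-7}\sqrt{g_L}$. This suffices because $\kappa\ge16$. ∎
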